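\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\tb}{\tilde\beta}
\newcommand{\hS}{\hat S}
\newcommand{\FDR}{\mathrm{FDR}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{Tr}
\title{The Signal Strength Needed for FDR Control with Correlated Features}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Knockoff filters lose power when features are strongly correlated, and the pseudo knockoff filter of \cite{CHH} recovers some of it at the cost of the false discovery rate (FDR) guarantee. We determine how much loss is unavoidable. For every design matrix and every set of $k$ signals with generic values, we find the optimal number of true discoveries among all procedures with finite-sample FDR control, up to a constant factor in the signal size, a factor $1-q$ in the level $q$ and an arbitrarily small fraction of $k$. Nearly all the signals can be reported when their squared size exceeds a multiple of $\lambda/\sqrt{k}$, and not below a smaller multiple. Here $\lambda$ is roughly the $qk$-th largest eigenvalue of the covariance of their least squares estimates. The lower bound holds even for procedures designed with knowledge of the true coefficients. It is attained by a filter that controls the FDR for every design, including singular ones, and needs only an accurate pilot estimate to be optimal. For a square Gaussian design the threshold for the squared signal-to-noise ratio is $\log(n/k)+n/k^{3/2}$, whereas least squares tests need order $n$. We also show that, at small levels and under a standard lattice assumption, polynomial-time procedures can be powerless where others have full power.
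\end{abstract}

\section{Introduction}

Correlation makes it hard to tell which of many features affect a response, and harder still to do so with a guarantee on the FDR. Much work has gone into procedures that suffer less from it. This paper studies the limit of that effort: for a given design, how strong must the signals be before \emph{some} procedure with FDR control can report them?

\subsection{A brief review of FDR control with correlated features}

Let $y=X\beta+\sigma z$, where $X$ is an arbitrary fixed $n\times p$ matrix, $z\sim N(0,I_n)$ and $\sigma>0$ is known. A procedure is a possibly randomized map from $y$ to a set $\hS\subset\{1,\dots,p\}$. It is \emph{valid at level $q$} if
\[
\FDR_\beta=E_\beta\left[\frac{|\hS\setminus\supp\beta|}{|\hS|\vee1}\right]\le q\qquad\text{for every }\beta\in\R^p .
\]
We write $S=\supp\beta$ and $k=|S|$. When $X$ has full column rank, $\Gamma=\sigma^2(X^TX)^{-1}$ is the covariance of the least squares estimate.

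The knockoff filter of Barber and Cand\`es \cite{BC} is valid, but correlation can force each knockoff to be almost a copy of its feature. Chen, Hou and Hou \cite{CHH} relaxed the knockoff constraints and observed large gains in power. They left FDR control open; thresholds of this type can fail when the null signs are dependent \cite{Zhang}. Li and Fithian \cite{LF} showed that the loss is intrinsic to fixed-design knockoffs, all of which pay for the largest eigenvalue of $\Gamma$ when its eigenvector is dense.

Tests based on individual least squares coefficients pay instead for the diagonal of $\Gamma$. The Benjamini--Hochberg procedure applied to them is not always valid \cite{Dob,Lei}, but conditional calibration repairs it \cite{FL}. There are also hybrids with knockoffs \cite{LFL,ST} and weights that exploit sparsity \cite{SJ}. All these methods require full column rank. To our knowledge, there has been no design-by-design account of what an arbitrary valid procedure can achieve.

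\subsection{Redundant features}

For $T\subset\{1,\dots,p\}$, let $Q_T$ be the orthogonal projection onto the part of the column space of $X$ that is orthogonal to the columns outside $T$. Put
\[
M_T=\sigma^{-2}X_T^TQ_TX_T .
\]
This is the scaled Gram matrix of the features in $T$ after all other features have been regressed out. It is defined for every $X$, and it equals $(\Gamma_{TT})^{-1}$ when $\Gamma$ exists. We call $T$ \emph{$A$-redundant} if
\[
A^2\|M_T\|_F\le1,
\]
where $\|\cdot\|_F$ is the Frobenius norm. We will see that signals of size much less than $A$ on such a set can be imitated by a model in which most of them are zero.

For a vector $w$ of nonnegative weights, write $w(T)=\sum_{j\in T}w_j$, and let $|w|$ be the total weight. Define $K_S(q,A)$ to be the largest integer $r$ for which some $w\in[0,1]^S$ satisfies
\begin{equation}\label{eq:K}
|w|=r,\qquad w(T)\le qr\quad\text{for every $A$-redundant }T\subset S .
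\end{equation}
Equivalently, one can draw $r$ signals at random so that no redundant set contains, on average, more than a fraction $q$ of them.

\subsection{A certification filter}

Our procedure starts from a \emph{pilot} $\tb\in\R^p$. The pilot may be any estimate computed from one half of the data, or a guess based on outside information. The other half is used to decide which subsets of $\supp\tb$ could be entirely null. The filter then solves \eqref{eq:K} with these subsets in place of the redundant ones. It has two tuning parameters, $\alpha$ and $\tau$, and is defined in Section \ref{sec:filter}.

Validity needs no assumption on $X$, on $\beta$ or on the pilot. For power we use two notions.
\begin{itemize}
\item $\beta$ is \emph{$A$-diffuse on $S$} if it vanishes outside $S$ and its coordinates in $S$ are independent, with densities bounded by $1/A$. Examples are the uniform laws on $[-A,A]^S$ and on $[A,2A]^S$.
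\item The pilot is \emph{$c$-accurate} if $\|\tb-\beta\|\le cA\sqrt k$ and $|\supp\tb\,\triangle\,S|\le ck$.
\end{itemize}
Accuracy asks only for a small constant relative error.

\subsection{Matching bounds on the power}

\begin{thm}\label{thm:main}
For each $\e\in(0,1/2]$ there are constants $c,C>0$, depending only on $\e$, such that the following holds for every $X$ and $\sigma$, every $S$ of size $k\ge C$, every $A>0$ and every $q\in(\e,1)$.
\begin{enumerate}
\item[(a)] The certification filter with $\alpha=\e/2$ and $\tau=cA^2\sqrt k$ is valid at level $q$, whatever the pilot. If $\beta$ is $A$-diffuse on $S$, then
\[
P\Big(|\hS\cap S|\ge K_S(q-\e,cA)-\e k\Big)\ge1-\e-P(\text{the pilot is not $c$-accurate}).
\]
\item[(b)] Take any procedure that is valid at level $q$, and any fixed $\beta$ with support $S$ and $\max_j|\beta_j|\le A$. For every $q_1\in(0,1)$,
\[
P_\beta\Big(|\hS\cap S|>K_S(q_1,CA)+\e k\Big)\le\FDR_\beta+\frac{q+\e}{q_1}.
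\]
\end{enumerate}
\end{thm}

The bound in (b) is less than one as soon as $q_1>(q+\e)/(1-q)$. It applies to procedures tailored to the true $\beta$. One such procedure is our filter with $\beta$ itself as the pilot, and for it the last term in (a) vanishes. So for uniform amplitudes the two parts determine the power envelope of all valid procedures, on every design and every support. A procedure that does not know $\beta$ reaches the envelope whenever it can estimate $\beta$ accurately.

For the recovery of nearly all the signals, the answer reduces to one eigenvalue. Let $\mu_1\le\dots\le\mu_k$ be the eigenvalues of $M_S$. When $\Gamma$ exists, $1/\mu_j$ is the $j$-th largest eigenvalue of $\Gamma_{SS}$.

\begin{cor}\label{cor:spec}
There are constants $c',C'>0$, depending only on $\e$, with the following properties.
\begin{enumerate}
\item[(a)] In the setting of Theorem \ref{thm:main}(a), let $0\le q_0\le q-2\e$ and suppose that $A^2\sqrt k\,\mu_{\lfloor q_0k\rfloor+1}\ge C'$. Then $|\hS\cap S|\ge(1-\e)k$ with the probability given there.
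\item[(b)] In the setting of Theorem \ref{thm:main}(b), let $3\e<q_1<1$ and suppose that $A^2\sqrt k\,\mu_{\lceil q_1k\rceil}\le c'$. Then
\[
P_\beta\big(|\hS\cap S|>(1-\e)k\big)\le q+\frac{q+\e}{q_1-3\e}.
\]
\end{enumerate}
\end{cor}

The threshold is therefore
\begin{equation}\label{eq:thr}
A^2\asymp\frac{\lambda_j(\Gamma_{SS})}{\sqrt k},\qquad\text{with $j$ between about $qk$ and $\frac{qk}{1-q}$},
\end{equation}
where $\lambda_j$ is the $j$-th largest eigenvalue. The leading eigenvalues, which defeat knockoffs and inflate the least squares variances, play no role. They may even be infinite. The remaining ones are discounted by a factor $\sqrt k$.

\paragraph{Earlier ideas used here.}
Bounding the number of nulls by testing subsets is due to Genovese and Wasserman \cite{GW} and Goeman and Solari \cite{GS}. Meinshausen \cite{Mei} obtained inference on groups of correlated features without conditions on the design, and strong factors are commonly removed before testing \cite{FHG}. The gain of $\sqrt k$ is the phenomenon behind the honest confidence balls of Li \cite{Li}, Baraud \cite{Bar} and Robins and van der Vaart \cite{RV}. Lemma \ref{lem:ell} is a version of the construction in \cite{RV}. We split the data by adding noise as in \cite{TT}, and the lower bound uses Ingster's second moment method \cite{IS}. Our contribution is the quantity \eqref{eq:K} and the proof that it governs both sides of the problem for all designs.

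Section \ref{sec:filter} constructs the filter and proves its validity. Section \ref{sec:designs} evaluates the threshold for several designs. Section \ref{sec:analysis} proves the main results and discusses computation. Two technical proofs are in the appendices.

\section{A certification filter}\label{sec:filter}

\subsection{Residual Gram matrices and a family of seminorms}

Let $J\subset T$. The matrix $M_{T\setminus J}$ is the Gram matrix of the vectors $\sigma^{-1}Q_TX_j$, $j\in T\setminus J$, after the span of $Q_TX_J$ has been projected out. Padding it with zeros, we have
\begin{equation}\label{eq:schur}
M_T-M_{T\setminus J}\succeq0,\qquad\mathrm{rank}(M_T-M_{T\setminus J})\le|J| .
\end{equation}
For $\tau>0$ and $x\in\R^T$, define a seminorm by
\begin{equation}\label{eq:norm}
\|x\|_T^2=\min_{u\in\R^p}\Big\{\frac{\|Xu\|^2}{\sigma^2}+\frac{\|x-u_T\|^2}{\tau}\Big\}=x^TH_Tx,\qquad H_T=M_T(I+\tau M_T)^{-1}.
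\end{equation}
The second expression follows by minimizing first over $u_{T^c}$ and then diagonalizing $M_T$. The first expression shows that
\begin{equation}\label{eq:mono}
\|x_T\|_T\le\|x\|_R\le\|x\|/\sqrt\tau\qquad\text{for }T\subset R,\ x\in\R^R .
\end{equation}

\subsection{Construction of the filter}

Fix $\alpha\in(0,q)$.

\paragraph{Splitting the data.}
Draw an independent $\zeta\sim N(0,I_n)$ and put $y^\pm=y\pm\sigma\zeta$. Given $\beta$, these are independent $N(X\beta,2\sigma^2I_n)$ vectors. Compute the pilot $\tb$ and the parameter $\tau>0$ without using $y^-$. Let $R=\supp\tb$ and $r=|R|$. If $r=0$, select nothing.

\paragraph{A confidence ellipsoid.}
Let $\sigma^{-1}Q_RX_R=\sum_is_iu_iv_i^T$ be a singular value decomposition with all $s_i>0$. Put
\[
Z_i=\frac{u_i^T(y^--X\tb)}{\sigma},\qquad Y=\sum_i\frac{Z_i^2-2}{1+\tau s_i^2},\qquad U=2Y+\frac{14\sqrt r}{\alpha}.
\]

\paragraph{Selection.}
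Call $T\subset R$ \emph{plausible} if it is empty or $\|\tb_T\|_T^2\le U$. By \eqref{eq:mono}, subsets of plausible sets are plausible. Choose $w\in[0,1]^R$ with the largest integer total weight such that
\begin{equation}\label{eq:LP}
w(T)\le(q-\alpha)|w|\quad\text{for every plausible }T .
\end{equation}
The choice $w=0$ is always allowed. Draw a set $\hS\subset R$ of size exactly $|w|$ with inclusion probabilities $w_j$, for instance by systematic sampling.

\paragraph{Relation to the pseudo knockoff filter.}
In the orthogonal construction of \cite{CHH}, the sum and the difference of the least squares coefficients are independent $N(\beta,2\Gamma)$ vectors. They can play the roles of $y^+$ and $y^-$, and the half Lasso is then a pilot. The pseudo knockoff filter goes on to count signs in the second half of the data. We use that half to measure the error of the pilot.

\subsection{FDR control}

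\begin{lem}\label{lem:ell}
Fix $\beta$, and let $x=\beta_R-\tb_R$ and $D=\|x\|_R^2$. Conditional on $(\tb,\tau)$, with probability at least $1-\alpha$,
\begin{equation}\label{eq:event}
D\le U\le3D+28\sqrt r/\alpha .
\end{equation}
\end{lem}

\begin{proof}
Each $u_i$ is orthogonal to the columns outside $R$. So the $Z_i$ are independent $N(\theta_i,2)$ variables with $\theta_i=s_iv_i^Tx$, and there are at most $r$ of them. Hence $EY=\sum_i\theta_i^2/(1+\tau s_i^2)=D$. Since $\mathrm{Var}(Z_i^2)=8(1+\theta_i^2)$, we have $\mathrm{Var}\,Y\le8(r+D)$. By Chebyshev's inequality, with probability at least $1-\alpha$,
\[
|Y-D|\le\sqrt{8r/\alpha}+\sqrt{8D/\alpha}\le D/2+7\sqrt r/\alpha .
\]
This gives both inequalities.
\end{proof}

\begin{prop}\label{prop:valid}
For every design, every pilot and every $\tau$, the filter is valid at level $q$.
\end{prop}

\begin{proof}
Let $T=R\setminus S$. Then $\tb_T=-x_T$, so $\|\tb_T\|_T^2\le D$ by \eqref{eq:mono}. On the event \eqref{eq:event}, $T$ is therefore plausible. By \eqref{eq:LP}, the false discovery proportion, averaged over the final draw, is then at most $q-\alpha$. The complementary event contributes at most $\alpha$.
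\end{proof}

The same event gives a uniform bound on the false discovery proportion: every subset of $R$ contains no more nulls than its largest plausible subset has elements.

\section{Some special design matrices}\label{sec:designs}

In this section $\e$ and $c$ are as in Theorem \ref{thm:main}. The constants $C_1,C_2,c_2$ depend only on $\e$, and $k$ is large enough in terms of $\e$.

\subsection{Designs with a sparse eigenvalue bound}

\begin{prop}\label{prop:pilot}
Suppose that $\|Xv\|^2\ge\|v\|^2/2$ for all $v$ with at most $2k$ nonzero entries, and that $\beta$ is $A$-diffuse on $S$ with $A^2\ge C_1\sigma^2\log(ep/k)$. Then there is a pilot, depending only on $(X,y^+,k,A,\e)$, that is $c$-accurate with probability at least $1-\e$.
\end{prop}

\begin{proof}
Let $\hat\beta$ minimize $\|y^+-Xb\|$ over $k$-sparse $b$. Comparison with $b=\beta$ shows that $\|X(\hat\beta-\beta)\|$ is at most twice the largest norm of a projection of the noise onto $2k$ columns. A chi-square tail bound and a union bound give the standard estimate \cite{RWY}
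\[
\|\hat\beta-\beta\|^2=O\big(\sigma^2k\log(ep/k)\big)\quad\text{with probability at least }1-e^{-k}.
\]
Let $t=cA/20$, and obtain $\tb$ by setting to zero the entries of $\hat\beta$ of absolute value at most $t$. For large $C_1$ we have $\|\hat\beta-\beta\|^2\le ckt^2/2$, so at most $ck/2$ coordinates have error above $t$. Each signal has $|\beta_j|\le2t$ with probability at most $c/5$. By Hoeffding's inequality, at most $ck/2$ signals do so, with probability at least $1-\e/2$. Every index in $\supp\tb\,\triangle\,S$ is of one of these two kinds. Finally, $\|\tb-\beta\|\le\|\hat\beta-\beta\|+t\sqrt k\le cA\sqrt k$.
\end{proof}

The term $\log(ep/k)$ is the usual price of locating an unknown support. For columns of bounded norm and large $p/k$, Fano's inequality makes it necessary even without FDR control. For these designs the full threshold is thus the sum of $\sigma^2\log(ep/k)$ and the right side of \eqref{eq:thr}.

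\subsection{A precision matrix with a common factor}

Let $X^TX=(I+b\one\one^T)^{-1}$ with $0\le b\le\infty$. This is the population version of the hardest example in \cite{CHH}, and a basic example of the failure of knockoffs in \cite{LF}. The case $b=\infty$ means $X^TX=I-\one\one^T/p$. The least squares variances are $(1+b)\sigma^2$, and for $b=\infty$ no coefficient is identifiable.

Nevertheless $\mu_2=\dots=\mu_k=\sigma^{-2}$ for every $b$, and the hypothesis of Proposition \ref{prop:pilot} holds if $k\le p/4$. Let $q\ge3\e$. By Corollary \ref{cor:spec}(a) with $q_0=\e$, the filter finds $(1-\e)k$ signals with probability at least $1-2\e$ once $A^2\ge C_2\sigma^2\log(ep/k)$, \emph{uniformly in $b$}.

This example also shows that Theorem \ref{thm:main}(a) needs some genericity. For $b=\infty$, the vectors $A\one_S$ and $A\one_S-A\one$ give the same data and have complementary supports. Adding the two FDR constraints shows that every valid procedure has $P(\hS\ne\emptyset)\le2q$ at this $\beta$.

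\subsection{Gaussian designs}

\begin{prop}\label{prop:gauss}
Let $X$ have independent $N(0,1/n)$ entries, let $S$ be fixed, and let $\beta_S$ be uniform on $[-A,A]^S$. Let $q>3\e$, put $m=n-p+k$, and assume $k\log(ep/k)\le c_0n$ for a small absolute constant $c_0$. The following hold with probability tending to one over $X$ as $k\to\infty$.
\begin{enumerate}
\item[(i)] If $p-n\le(q-3\e)k$ and
\[
A^2\ge C_2\sigma^2\Big(\log\frac{ep}k+\frac n{m\sqrt k}\Big),
\]
then the filter with the pilot of Proposition \ref{prop:pilot} has $P(|\hS\cap S|\ge(1-\e)k)\ge1-2\e$.
\item[(ii)] If $p-n\le(q-3\e)k$ and $A^2\le c_2\sigma^2n/(m\sqrt k)$, then every valid procedure has $P(|\hS\cap S|>\e k)\le2q+\e$.
\item[(iii)] If $p-n\ge q_1k$ with $0<q_1\le1$, then for every $A$, every valid procedure has $P(|\hS\cap S|>\e k)\le q+(q+\e)/q_1$.
\end{enumerate}
\end{prop}

\begin{proof}
For an $m\times\ell$ standard Gaussian matrix $G$, with probability at least $1-2e^{-t^2/2}$, all unit vectors $v$ satisfy $\sqrt m-\sqrt\ell-t\le\|Gv\|\le\sqrt m+\sqrt\ell+t$ \cite{DS}. Applied to all sets of $2k$ columns of $X$, this verifies the design condition of Proposition \ref{prop:pilot}.

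In (i) and (ii) we have $m\ge3\e k$, and $n\sigma^2M_S$ is the Gram matrix of an $m\times k$ standard Gaussian matrix. For (i), put $q_0=q-2\e$ and $\ell=k-\lfloor q_0k\rfloor$. Then $\ell/m\le(1+\e)^{-1}+o(1)$. By interlacing with an $\ell\times\ell$ principal submatrix,
\[
n\sigma^2\mu_{\lfloor q_0k\rfloor+1}\ge(\sqrt m-\sqrt\ell-m^{1/4})^2 .
\]
The right side is at least a constant times $m$, so Corollary \ref{cor:spec}(a) applies.

For (ii), $\|M_S\|_F\le\sqrt k\,\mu_k$ is at most a constant times $m\sqrt k/(n\sigma^2)$. For small $c_2$, the set $S$ itself is $CA$-redundant, so $K_S(q_1,CA)=0$ for all $q_1<1$. Apply Theorem \ref{thm:main}(b) and let $q_1\uparrow1$.

For (iii), every set $T$ of $\lceil q_1k\rceil$ signals has $M_T=0$, because the other columns span $\R^n$. For any $w$, one of these sets has $w(T)\ge q_1|w|$. Hence $K_S(q_2,CA)=0$ for all $q_2<q_1$. Apply Theorem \ref{thm:main}(b) and let $q_2\uparrow q_1$.
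\end{proof}

Thus fixed-design FDR control with high power extends to $p>n$, although validity is required at all $\beta$, sparse or not. It breaks down when $p-n$ passes a point between $qk$ and $qk/(1-q)$. For $n=p$ and $k=n^\gamma$ with $0<\gamma<1$, the threshold is
\[
A^2/\sigma^2\asymp\log n+n^{1-3\gamma/2},
\]
while the least squares variances are of order $n\sigma^2$. Up to constants, FDR control costs nothing beyond estimation exactly when $\gamma\ge2/3$.

\section{Analysis of the filter and of its competitors}\label{sec:analysis}

We need two lemmas, whose proofs are in Appendix \ref{app:lem}. The first says that a diffuse vector cannot be small for any quadratic form that has many large eigenvalues.

\begin{lem}\label{lem:gen}
Let $\beta$ be $A$-diffuse on $S$, let $\eta\in(0,1)$ and $\tau>0$, and put $\kappa=8^{-1/\eta}\sqrt{\eta/(4\pi e)}$. Let $H_T$, $T\subset S$, be any deterministic positive semidefinite matrices of size $|T|$. With probability at least $1-e^{-k}$, every $T$ for which $H_T$ has at least $\eta k$ eigenvalues $\ge1/(2\tau)$ satisfies
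\[
\beta_T^TH_T\beta_T>\kappa^2A^2k/\tau .
\]
\end{lem}

The second turns a count of eigenvalues into a redundant set. It is a statement of restricted invertibility type \cite{BT}.

\begin{lem}\label{lem:prune}
Let $|T|\le k$, $\mu>0$ and $\eta\in(0,1)$. If $M_T$ has at most $\ell$ eigenvalues greater than $\mu$, then there is $T'\subset T$ with
\[
|T\setminus T'|\le\ell+2\eta k,\qquad\|M_{T'}\|_F\le\eta^{-3/2}\mu\sqrt k .
\]
\end{lem}

\subsection{The power of the filter}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Validity is Proposition \ref{prop:valid}. Let $\eta=\e^2/20$, take $\kappa$ from Lemma \ref{lem:gen}, and put
\[
c=\min\{\eta^{3/2},\ \kappa/4,\ \kappa^2\alpha/640\},\qquad B=\kappa^2A^2k/\tau=\kappa^2\sqrt k/c .
\]
Take $C$ so large that $\eta k\ge1$ and $e^{-k}\le\e/2$. We work on the event that the pilot is $c$-accurate, that \eqref{eq:event} holds, and that the conclusion of Lemma \ref{lem:gen} holds for the matrices in \eqref{eq:norm}. This event has the probability claimed.

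\emph{Plausible sets of signals are almost redundant.} By \eqref{eq:mono} and accuracy, $D\le c^2A^2k/\tau\le B/16$. Since $r\le2k$,
\[
U\le\frac{3B}{16}+\frac{40\sqrt k}{\alpha}\le\frac B4 .
\]
If $T\subset R\cap S$ is plausible, then
\[
\|\beta_T\|_T\le\|\tb_T\|_T+\|x_T\|_T\le\sqrt B/2+\sqrt B/4<\sqrt B .
\]
By Lemma \ref{lem:gen}, $H_T$ has fewer than $\eta k$ eigenvalues $\ge1/(2\tau)$. So $M_T$ has fewer than $\eta k$ eigenvalues above $1/\tau$. Lemma \ref{lem:prune} gives $T'\subset T$ with $|T\setminus T'|\le3\eta k$ and
\[
(cA)^2\|M_{T'}\|_F\le c^2A^2\eta^{-3/2}\sqrt k/\tau=c\,\eta^{-3/2}\le1 .
\]
Thus $T'$ is $cA$-redundant.

\emph{A feasible weight vector.} Put $q_0=q-\e$ and $K=K_S(q_0,cA)$. We may assume $K>\e k$. Let $w^*$ attain $K$ in \eqref{eq:K}. Restrict it to $R\cap S$, and scale it down so that its total weight is $\lfloor w^*(R\cap S)\rfloor$. Call the result $w$. As $|S\setminus R|\le\eta k$,
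\[
|w|\ge K-2\eta k\ge(1-\e/10)K .
\]
If $T$ is plausible, so is $T\cap S$, and the previous step gives
\[
w(T)\le q_0K+3\eta k\le(q_0+3\e/20)K\le(q_0+\e/2)|w|=(q-\alpha)|w| .
\]
So $w$ satisfies \eqref{eq:LP}, and the filter selects at least $K-2\eta k$ features. At most $|R\setminus S|\le\eta k$ of them are null, and $3\eta\le\e$.
\end{proof}

\subsection{A bound for every valid procedure}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Take $C\ge\e^{-5/2}$. Let $t$ be the smallest integer greater than $K_S(q_1,CA)+\e k$, and let $\mathcal E=\{|\hS\cap S|\ge t\}$. Define
\[
w_j=E_\beta\left[\frac{\one_{\mathcal E}\,\one\{j\in\hS\}}{|\hS|\vee1}\right],\qquad j\in S .
\]

\emph{Step 1: $w(T)\le q+\e$ for every $CA$-redundant $T\subset S$.}
Let $\rho=\e^2/2$, and let $I_j$, $j\in T$, be independent Bernoulli$(\rho)$ variables. Define a random vector $\beta'$ by $\beta'_j=\beta_jI_j/\rho$ on $T$, and put $\Delta=\beta'_T-\beta_T$. The vector $X_T\Delta-Q_TX_T\Delta$ lies in the span of the columns outside $T$. We can therefore choose $\beta'_{T^c}$ so that
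\[
X(\beta'-\beta)=Q_TX_T\Delta .
\]
Let $P'$ be the law of $y$ when its coefficient vector is drawn as $\beta'$.

The $\Delta_j$ are independent and centered, and each lies in an interval of length at most $A/\rho$. By Hoeffding's lemma, $Ee^{u^T\Delta}\le e^{v^2\|u\|^2/2}$ for all $u$, where $v=A/\e^2$. Redundancy gives $v^2\|M_T\|_F\le\e$. Let $\Delta'$ be an independent copy of $\Delta$ and let $g$ be an independent standard Gaussian vector. Then
\begin{align*}
1+\chi^2(P'\,\|\,P_\beta)&=Ee^{\Delta^TM_T\Delta'}\le Ee^{v^2\|M_T\Delta'\|^2/2}=Ee^{v\,g^TM_T\Delta'}\le Ee^{v^4\|M_Tg\|^2/2}\\
&=\det(I-v^4M_T^2)^{-1/2}\le(1-\e^2)^{-1/2}\le1+\e^2 .
\end{align*}
So $P'$ and $P_\beta$ are within $\e/2$ in total variation.

Under $\beta'$, all but $\sum_jI_j$ of the features in $T$ are null. On $\mathcal E$ we have $|\hS|\ge t>\e k$. Applying validity to each realization of $\beta'$ gives
\[
w(T)\le E'\left[\frac{\one_{\mathcal E}\,|\hS\cap T|}{|\hS|\vee1}\right]+\frac\e2\le q+\frac{\rho k}{\e k}+\frac\e2=q+\e .
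\]

\emph{Step 2: the total weight is small.}
On $\mathcal E$ we have $|\hS\cap S|\ge t$, so $|w|\ge t\,w_j$ for each $j$. If $|w|>0$, the vector $tw/|w|$ therefore lies in $[0,1]^S$ and has total weight $t>K_S(q_1,CA)$. It must violate \eqref{eq:K}, so $w(T)>q_1|w|$ for some $CA$-redundant $T\subset S$. By Step 1, $|w|\le(q+\e)/q_1$. Finally,
\[
P_\beta(\mathcal E)=|w|+E_\beta\left[\frac{\one_{\mathcal E}\,|\hS\setminus S|}{|\hS|\vee1}\right]\le\frac{q+\e}{q_1}+\FDR_\beta .\qedhere
\]
\end{proof}

\subsection{The spectral threshold}

\begin{proof}[Proof of Corollary \ref{cor:spec}]
(a) Put $\mu=\mu_{\lfloor q_0k\rfloor+1}$ and $C'=\e^{-1/2}c^{-2}$. Let $T\subset S$ be $cA$-redundant. The matrix $M_S$ has at least $k-q_0k$ eigenvalues $\ge\mu$. By \eqref{eq:schur}, $M_T$ has at least $|T|-q_0k$ of them. Hence
\[
|T|-q_0k\le\|M_T\|_F^2/\mu^2\le(cA)^{-4}\mu^{-2}\le\e k .
\]
So $w=\one_S$ shows that $K_S(q-\e,cA)=k$, and Theorem \ref{thm:main}(a) applies.

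(b) Put $c'=(\e/2)^{3/2}C^{-2}$. Apply Lemma \ref{lem:prune} to $S$ with $\eta=\e/2$, $\mu=c'/(A^2\sqrt k)$ and $\ell=k-\lceil q_1k\rceil$. It gives a $CA$-redundant set $T'$ with $|T'|\ge(q_1-\e)k$. If $w\in[0,1]^S$ and $|w|>(1-2\e)k$, then
\[
w(T')\ge|T'|-(k-|w|)>(q_1-3\e)k\ge(q_1-3\e)|w| .
\]
Thus $K_S(q_1-3\e,CA)\le(1-2\e)k$, and Theorem \ref{thm:main}(b) applies.
\end{proof}

\subsection{The cost of computation}

The program \eqref{eq:LP} can have exponentially many constraints. If $M_R\succeq I/\tau$, sorting gives a valid substitute. Then $H_R\succeq I/(2\tau)$, so on the event \eqref{eq:event} the nulls in $R$ satisfy $\sum_j\tb_j^2\le2\tau U$. One may therefore select all of $R$ when the $\lfloor(q-\alpha)r\rfloor+1$ smallest values of $\tb_j^2$ on $R$ sum to more than $2\tau U$.

In general, at least at small levels, an expensive search appears to be unavoidable. Fix an integer $\nu\ge3$ and let $p=d^\nu$ with $d\to\infty$. In the \emph{continuous learning with errors} (CLWE) problem we see $p$ pairs $(a_i,b_i)$, with independent $a_i\sim N(0,I_d/2\pi)$. In the uniform case, the $b_i$ are independent and uniform on $[0,1)$, independently of the $a_i$. In the planted case,
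\[
b_i=2\sqrt d\,a_i^Tv+\xi_i\bmod1,
\]
where $v$ is a hidden uniformly random unit vector and the $\xi_i\sim N(0,p^{-4}/2\pi)$ are independent. The \emph{CLWE assumption} is that every polynomial-time test between the two cases has advantage tending to zero. Bruna, Regev, Song and Tang \cite{BRST} support it by a quantum reduction from approximating worst-case lattice problems within polynomial factors. We follow their convention of computing with real-valued samples.

\begin{thm}\label{thm:hard}
Let $n=p=d^\nu$, $q=1/d$ and $\sigma=1/p$, and let $\beta$ be uniform on $[0,1]^p$. There is a random design, independent of $\beta$, with the following properties as $d\to\infty$.
\begin{enumerate}
\item[(a)] Some procedure that is valid at level $q$ selects every feature with probability tending to one.
\item[(b)] Under the CLWE assumption, any polynomial-time procedure that is valid at level $q$ for all designs and pilots selects nothing with probability tending to one. This holds even if it is given $\beta$ as its pilot.
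\end{enumerate}
\end{thm}

Since the correct answer is handed to the procedure, the difficulty lies entirely in the FDR guarantee. The proof is in Appendix \ref{app:hard}.

\section{Concluding remarks}

FDR-controlled selection with correlated features splits into two tasks. One is to estimate $\beta$, by any method and with no guarantee. The other is to certify the result, and Theorem \ref{thm:main} gives the cost of this task for every design. The cost can be smaller than the least squares variance by a power of $n$.

The results have limits. The noise level is assumed known. The constant $c$ is exponentially small in $1/\e^2$, so the filter as tuned here establishes rates and is not a practical recommendation. Theorem \ref{thm:main} leaves a gap between the levels $q$ and $q/(1-q)$, and it does not resolve differences of fewer than $\e k$ discoveries. On designs where no accurate pilot can be computed, it gives the oracle envelope, which a data-driven procedure need not reach. We do not settle whether the pseudo knockoff filter itself controls the FDR on special designs, or whether Theorem \ref{thm:hard} has an analogue at a fixed level $q$.

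\appendix

\section{Proofs of Lemmas \ref{lem:gen} and \ref{lem:prune}}\label{app:lem}

We use an elementary small ball bound; see \cite{RuV} for much stronger results. Let $F$ be a matrix with $\ell$ linearly independent columns. Let $\xi\in\R^\ell$ have density at most $A^{-\ell}$, and let $u$ be a fixed vector. Then
\begin{equation}\label{eq:ball}
P(\|F\xi+u\|\le h)\le\det(F^TF)^{-1/2}\Big(\frac hA\sqrt{\frac{2\pi e}{\ell}}\Big)^{\ell}.
\end{equation}
Indeed, after projecting onto the range of $F$, the density is at most $A^{-\ell}\det(F^TF)^{-1/2}$. A ball of radius $h$ in $\R^\ell$ has volume at most $(2\pi eh^2/\ell)^{\ell/2}$.

\begin{proof}[Proof of Lemma \ref{lem:gen}]
Fix $T$ as in the statement and let $\ell=\lceil\eta k\rceil$. The principal minors of $H_T$ of order $\ell$ sum to the $\ell$-th elementary symmetric function of its eigenvalues, which is at least $(2\tau)^{-\ell}$. So some $J\subset T$ of size $\ell$ has $\det(H_T)_{JJ}\ge2^{-k}(2\tau)^{-\ell}$.

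Condition on the coordinates outside $J$, and apply \eqref{eq:ball} to the columns of $H_T^{1/2}$ indexed by $J$. This gives
\[
P\big(\beta_T^TH_T\beta_T\le\kappa^2A^2k/\tau\big)\le2^{k/2}\big(\kappa\sqrt{4\pi ek/\ell}\,\big)^\ell\le2^{k/2}8^{-k}.
\]
There are at most $2^k$ sets $T$, and $2^{3k/2}8^{-k}\le e^{-k}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prune}]
We delete features in two stages. The first uses the maximum volume principle of rank-revealing factorizations \cite{GE}, and the second uses greedy pivoting.

Put $s=\mu/\eta$. Choose $J\subset T$ to maximize $s^{-|J|}\det(M_T)_{JJ}$, where the empty set has value $1$. Then $G=(M_T)_{JJ}$ is invertible. Adding an index $j$ to $J$ multiplies the determinant by $(M_{T\setminus J})_{jj}$. Removing an index $j$ multiplies it by $(G^{-1})_{jj}$. By maximality,
\[
(M_{T\setminus J})_{jj}\le s\quad(j\in T\setminus J),\qquad(G^{-1})_{jj}\le1/s\quad(j\in J).
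\]
Thus $\tr G^{-1}\le\eta|J|/\mu$, so at most $\eta|J|$ eigenvalues of $G$ are $\le\mu$. By interlacing, $M_T$ has at least $(1-\eta)|J|$ eigenvalues above $\mu$. Hence $|J|\le\ell+\eta k$.

Now start from $V=T\setminus J$, for which $\tr M_V\le ks$. Deleting an index $j$ with $(M_V)_{jj}>0$ lowers the trace by $\sum_i(M_V)_{ij}^2/(M_V)_{jj}$. For the best $j$, this is at least
\[
\frac{\|M_V\|_F^2}{\tr M_V}\ge\frac{\|M_V\|_F^2}{ks}.
\]
Keep deleting the best index as long as $\|M_V\|_F^2>ks^2/\eta$. Each deletion lowers the trace by more than $s/\eta$, so there are at most $\eta k$ deletions. The final set $T'$ has $\|M_{T'}\|_F\le s\sqrt{k/\eta}=\eta^{-3/2}\mu\sqrt k$.
\end{proof}

\section{Proof of Theorem \ref{thm:hard}}\label{app:hard}

Let $L$ be the $p\times d$ matrix with rows $a_i^T$. Let $X$ be the orthogonal projection of $\R^p$ onto the orthogonal complement of $\one$ and the columns of $L$. Its kernel has dimension at most $d+1$.

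\paragraph{Part (a).}
Put $h=\sigma\sqrt{2\log(4p/q)}$ and $t=\lceil qp/2\rceil$. Select all features if every $u$ with $\|y-Xu\|_\infty\le h$ has fewer than $t$ zero coordinates. Otherwise select none. The true coefficient vector is such a $u$ with probability at least $1-q/2$. In that case the false discovery proportion is at most $q/2$, so the procedure is valid.

Suppose that it selects nothing. Then for some $T$ of size $t$ and some $f\in\ker X$,
\[
\|(\beta+\sigma z-f)_T\|\le h\sqrt t .
\]
Let $\ell=\lceil t/2\rceil$. For large $d$ we have $t-\ell\ge d+1$. So there is an orthogonal projection $\Pi$ of rank $\ell$ in $\R^T$, depending only on $X$ and $T$, that annihilates the restrictions to $T$ of all vectors in $\ker X$. Then $\|\Pi(\beta_T+\sigma z_T)\|\le h\sqrt t$.

The principal minors of $\Pi$ of order $\ell$ sum to $1$, so one of them is at least $2^{-t}$. By \eqref{eq:ball} with $A=1$, the last inequality has probability at most $2^{t/2}(6h)^{t/2}$ once $6h\le1$. There are at most $(2e/q)^t$ sets $T$. The failure probability is therefore at most $(48e^2h/q^2)^{t/2}$. It tends to zero because $h/q^2=O(d^{2-\nu}\sqrt{\log d})$.

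\paragraph{Part (b).}
Given a CLWE instance, form $X$, draw fresh noise $z$, and run the procedure on $y=Xb+\sigma z$ with pilot $b$. In the uniform case this is exactly the model of the theorem with $\beta=b$. By the CLWE assumption, it suffices to show that $P(\hS\ne\emptyset)\to0$ in the planted case.

In that case $b=2\sqrt d\,Lv+\xi+N$ for an integer vector $N$. By Gaussian tail bounds, with probability tending to one,
\[
\|\xi\|\le p^{-3/2},\qquad\max_i|N_i|\le d^{3/4}.
\]
Condition on such an $(L,v,\xi)$. Since $Xb=XN+X\xi$, the law of $y$ is within $\|\xi\|/\sigma\le p^{-1/2}$ of the law of $XN+\sigma z$ in total variation.

For every integer $l$ we have $XN=X(N-l\one)$, and the null features of $N-l\one$ form the set $T_l=\{i:N_i=l\}$. The sets $T_l$ with $|l|\le d^{3/4}$ partition the features. Applying validity to each of these coefficient vectors shows that, for the response $XN+\sigma z$,
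\[
P(\hS\ne\emptyset)=\sum_{|l|\le d^{3/4}}E\left[\frac{|\hS\cap T_l|}{|\hS|\vee1}\right]\le\frac{2d^{3/4}+1}{d}\to0 .
\]
This completes the proof. \qed

\end{document}
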